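# On the nondeformability of projective spaces and quadrics in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to T$ be a smooth proper morphism of algebraic spaces with $T$ connected. We show that if one geometric fiber is a projective space, or a smooth quadric of dimension at least three, then so is every geometric fiber. For complex manifolds these statements are theorems of Siu and of Hwang, answering a question of Kodaira and Spencer. Our results hold in positive and mixed characteristic, with no projectivity assumption. For projective space we also allow singular limits: a proper flat degeneration of $(\mathbb P^n,\mathcal O(1))$ with geometrically normal special fiber is trivial.

---

Kodaira and Spencer [KS] asked whether the complex structure of $\mathbb P^n$ can jump in a smooth family. The difficulty is that a smooth limit of projective manifolds need not be projective, so the limit of a line may contain curves of negative degree. The same difficulty arises over any discrete valuation ring once the total space is allowed to be an algebraic space. This paper answers the question in that setting, for projective spaces and for quadrics.

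Let $R$ be a discrete valuation ring, with no restriction on its characteristic or on that of its residue field.

**Theorem 1.** *Let $\mathcal X$ be a proper flat algebraic space over $R$ and let $L$ be a line bundle on $\mathcal X$. Suppose that the geometric generic fiber of $(\mathcal X,L)$ is $(\mathbb P^n,\mathcal O(1))$, $n\ge1$. If the geometric special fiber is normal, or more generally integral and unibranch, then $(\mathcal X,L)\simeq(\mathbb P^n_R,\mathcal O(1))$.*

**Theorem 2.** *Let $\mathcal X$ be a smooth proper algebraic space over $R$ whose geometric generic fiber is a smooth quadric of dimension $n\ge3$. Then the geometric special fiber is a smooth quadric.*

Theorem 2 fails for $n=2$, since $\mathbb P^1\times\mathbb P^1$ specializes to the Hirzebruch surface $\mathbb F_2$.

**Theorem 3.** *Let $X\to T$ be a smooth proper morphism of algebraic spaces with $T$ connected. If one geometric fiber is $\mathbb P^n$ (resp. a smooth quadric of dimension $n\ge3$), then all geometric fibers are.*

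In Theorem 1 it is essential that $\mathcal O(1)$ extend to a line bundle. If $t$ is a uniformizer and $f$ is a form of degree $r\ge2$ with smooth reduction, then the hypersurface $f(x_0,\dots,x_n)=tw$ in $\mathbb P(1,\dots,1,r)$, $n\ge2$, degenerates $\mathbb P^n$ to a normal singular cone. Irreducibility of the special fiber is also needed, as one sees by blowing up a closed point of $\mathbb P^n_R$.

**Previous results.** For smooth families of compact complex manifolds, nondeformability was proved by Siu for $\mathbb P^n$ [S1] and by Hwang for quadrics [H]. In dimension three there are also topological characterizations among Moishezon manifolds, see [N], [Ko]. Hwang and Mok [HM] treated all irreducible Hermitian symmetric spaces of compact type under the assumption that the limit is Kähler. Siu has announced an approach to removing that assumption [S2].

In arbitrary characteristic, the case of an ample limit line bundle follows from semicontinuity and Fujita's classification of polarized varieties of $\Delta$-genus zero [F]. Smooth models of rational surfaces over Dedekind schemes are studied in [BMP]. To our knowledge, Theorems 1–3 are new in positive and mixed characteristic, and the singular case of Theorem 1 is new in characteristic zero as well.

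**Schemes and algebraic spaces.** A smooth complete variety of Picard number one is projective [Kl], so for families of schemes Theorem 3 reduces to Fujita's result. This reduction is not available for algebraic spaces, which are the algebraic counterpart of Moishezon spaces. Such spaces occur naturally in questions of good reduction. For example, simultaneous resolution of families of surfaces requires them [Ar], and it is in this category that the good reduction criterion for K3 surfaces is formulated [M].

**Cones and translations.** The affine cone over a projective cone is invariant under translation in the direction of the vertex. Our main step shows that this translation persists, to all infinitesimal orders, in a degeneration. We apply it to $\mathbb P^n$, which is a cone with any point as vertex, and to a tangent hyperplane section of a quadric.

Write $K$, $k$, $t$ for the fraction field, the residue field and a uniformizer of $R$. Given $(\mathcal Y,L)$ over $R$, with fibers $Y_K$ and $Y_0$, put
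$$\hat{\mathcal Y}=\operatorname{Spec}_{\mathcal Y}\bigoplus_{j\in\mathbb Z}L^j .$$
This is a $\mathbb G_m$-torsor over $\mathcal Y$, and sections of $L^j$ are functions of degree $j$ on it. If $L$ embeds $Y_K$, then $\hat Y_K$ is the affine cone with the origin removed.

**Proposition 4.** *Suppose $R$ is complete and $k$ is algebraically closed. Let $\mathcal Y$ be a proper flat algebraic space over $R$ with geometrically integral fibers of positive dimension. Let $L$ be a line bundle on $\mathcal Y$, let $U=H^0(\mathcal Y,L)$, and let $e\in\hat{\mathcal Y}(R)$. Assume:*

*(a) $U\otimes K$ embeds $Y_K$ as a cone with vertex $[e]$;*

*(b) there is $\lambda\in U$ with $\lambda(e)=1$;*

*(c) there is $s\in U$, nonzero on $Y_0$, such that $Y_0$ is unibranch at every closed base point of $U$ at which $s|_{Y_0}$ vanishes to order exactly one.*

*Then the divided derivatives $\partial^{(i)}$ on $\hat Y_K$, defined by*
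$$f(y+\tau e)=\sum_{i\ge0}(\partial^{(i)}f)(y)\,\tau^i,$$
*extend to regular differential operators on $\hat{\mathcal Y}$.*

Two ideas in the proof come from earlier work. The use of normalized limits of vector fields, and of multiplicative group actions, on a nonprojective central fiber goes back to [S1] and [H]. The use of derivations of negative degree to recognize cones and projective spaces is due to Mori and Sumihiro [MS] and to Wahl [W]. We do not use the results of these papers, and we need no deformation theory of rational curves.

**Other open problems.** The proof of Theorem 2 uses that the cone of lines through a point of a quadric is a divisor, whose limit is forced to be irreducible. On the remaining irreducible Hermitian symmetric spaces this cone has codimension at least two, and our argument does not settle their nondeformability.

**Question 5.** *In a smooth proper degeneration of a rational homogeneous space of Picard number one, does the cone of lines through a general section have irreducible limit?*

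**Question 6.** *Does Theorem 1 hold for every geometrically integral special fiber?*

## Proofs

We first outline the proof of Proposition 4. Rescale the translation vector to $c=t^me$, with $m$ chosen so that the translation has a regular and nontrivial limit. Because $L$ is a line bundle, a general orbit of the limit has a simple pole at infinity. It follows that the homotheties centered at $c$ have a fixed point on the special fiber, and that general points flow into such fixed points. If the special fiber is unibranch there, the local ring has no negative weights. This forces $c$ itself to specialize to the fixed point, which is possible only for $m=0$.

We use standard facts on algebraic spaces from [Kn] and [St]: the valuative criterion, Chow's lemma, Zariski's main theorem, the existence theorem, and the fact that a separated Noetherian algebraic space is a scheme near each point of codimension at most one. Local computations take place on étale charts. We also use the following.

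- An integral algebraic space of finite type over an algebraically closed field is unibranch at a closed point if and only if its complete local ring there is a domain. Being geometrically unibranch at a point is unaffected by extension of the ground field [EGA, 7.8.3 and 6.15.7].
- Abhyankar's inequality [Ab]: if a nontrivial valuation is centered at the maximal ideal of a Noetherian local domain $A$, then its residual transcendence degree is at most $\dim A-1$.
- A higher derivation of a ring $A$, that is, a ring homomorphism $A\to A[[\varepsilon]]$ congruent to the identity modulo $\varepsilon$, extends uniquely to every étale $A$-algebra.

The conclusions of Theorems 1 and 2 can be checked after an extension of discrete valuation rings. For Theorem 1 this is because the isomorphism will be the map given by $H^0(\mathcal X,L)$, which commutes with flat base change. So until the proof of Theorem 3, **$R$ is complete and $k$ is algebraically closed.**

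The following lemma supplies weight decompositions in all characteristics.

**Lemma 7.** *Let $A$ be a complete Noetherian local $R$-algebra with maximal ideal $\mathfrak m$ and residue field $k$. Let $h=\sum h_i\varepsilon^i$ be an $R$-linear higher derivation of $A$ whose coefficients commute and preserve $\mathfrak m$. Then there are $R$-linear projectors $\pi_j:A\to A$, $j\in\mathbb Z$, which commute with $h$-equivariant local homomorphisms and satisfy:*

*(i) if $hf=(1+\varepsilon)^lf$, then $\pi_lf=f$ and $\pi_jf=0$ for $j\ne l$;*

*(ii) if $h\psi=(1+\varepsilon)\psi$, then $\pi_{j+1}(\psi f)=\psi\,\pi_jf$ for all $f$.*

*The $\pi_j$ are continuous and preserve every $h$-stable ideal.*

*Proof.* The $h_i$ preserve each $\mathfrak m^N$. They generate a commutative Artinian $R$-algebra of endomorphisms of $A/\mathfrak m^N$, with residue fields $k$. Hence $A/\mathfrak m^N$ is a direct sum of simultaneous generalized eigenspaces, indexed by series $\chi\in1+\varepsilon k[[\varepsilon]]$. Let $\pi_j$ be the limit over $N$ of the projections onto the summands with $\chi=(1+\varepsilon)^j$.

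The series $(1+\varepsilon)^j$, $j\in\mathbb Z$, are pairwise distinct in $k[[\varepsilon]]$ in every characteristic. This gives (i). For (ii), the identity $h_i(\psi f)=\psi(h_i+h_{i-1})f$ shows that multiplication by $\psi$ carries the summand of $\chi$ into that of $(1+\varepsilon)\chi$. The other assertions follow from the construction. ∎

*Proof of Proposition 4.* Let $S$ be the coordinate ring of the affine cone over $Y_K$. By (a) and (b), $S=S'[\lambda]$ is a polynomial ring over the subring $S'$ generated by the linear forms vanishing at $e$. Write $F=F'(\lambda)$ for the corresponding fraction fields. Let $v$ be the order of vanishing along $\hat Y_0$. Then $v(t)=1$, and the residue field of $v$ is $\kappa=k(\hat Y_0)$.

*Step 1: the scale of the translation.* We have $\operatorname{trdeg}_k\kappa=\operatorname{trdeg}_KF$. The residue field of $v|_{F'}$ has transcendence degree at most $\operatorname{trdeg}_KF'$, so $\kappa$ is transcendental over it.

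Extend $v$ to $\overline{F'}(\lambda)$, with values in $\mathbb Q$, and let $\kappa'$ be the residue field of $\overline{F'}$. Take a rational function whose residue is transcendental over $\kappa'$, factor it into linear factors, and scale each factor to have value zero. One of the factors,
$$\mu=(\lambda-\lambda_0)/t^m,\qquad \lambda_0\in\overline{F'},\quad m\in\mathbb Q,$$
has transcendental residue, which we also call $\mu$. Thus
$$v\Big(\sum a_i\mu^i\Big)=\min_i v(a_i)\quad(a_i\in\overline{F'}),\qquad \kappa\subset\kappa'(\mu),\qquad \kappa\not\subset\kappa' .$$
Since $v(\lambda)\ge0$, we have $m\ge0$. Adjoining a root of $t$ to $R$ changes neither $Y_0$ nor the hypotheses, so we may assume $m\in\mathbb Z$.

Put $c=t^me$ and $D_i=t^{mi}\partial^{(i)}$. Then $D_i$ is the $i$-th divided derivative with respect to $\mu$. It preserves the valuation ring of $v$, and on $\kappa$ it induces the restriction of $\partial_\mu^{(i)}$.

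The $D_i$ extend to étale charts, and on such a chart they send a regular function to one that is regular on the generic fiber and at the generic points of the special fiber. As the special fiber is reduced, such a function is regular. Hence the $D_i$ form a higher derivation on $\hat{\mathcal Y}$, with $D_i$ of degree $-i$. It remains to prove that $m=0$.

The homotheties centered at $c$ give a second higher derivation,
$$(hf)(y)=f\big(c+(1+\varepsilon)(y-c)\big).$$
If $f$ is a local function of degree $j$, then
$$hf=\sum_{i\ge0}(-\varepsilon)^i(1+\varepsilon)^{j-i}D_if. \tag{1}$$
So $h$ is also regular on $\hat{\mathcal Y}$. Its coefficients commute, because homotheties with a common center commute. For $u\in U$ put $\psi_u=u-u(c)$. Then
$$h\psi_u=(1+\varepsilon)\psi_u. \tag{2}$$

**Assume from now on that $m>0$.**

*Step 2: the orbits have a simple pole.* Choose a smooth $k$-variety $W$ with $k(W)\subset\kappa'$ and $\kappa\subset k(W)(\mu)$. This inclusion defines a dominant rational map
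$$\gamma:W\times\mathbb P^1\dashrightarrow\hat Y_0 .$$
Since $Y_0$ is proper, after shrinking $W$ the induced map to $Y_0$ is regular along $W\times\{\infty\}$. Near that divisor $\gamma$ is a rational section of the pullback of $L^{-1}$. Shrinking again, we may write it as $\mu^d$ times a nowhere vanishing section, for some $d\in\mathbb Z$.

Let $w\in W$ be a general closed point, let $B$ be its complete local ring, and let $z\in Y_0$ be the image of $(w,\infty)$. Take an affine étale neighborhood $\operatorname{Spec}C_0$ of $z$ in $\mathcal Y$ on which $L$ has a generator $\sigma$. The corresponding chart of $\hat{\mathcal Y}$ has coordinate ring $C=C_0[\sigma^{\pm1}]=\bigoplus C_j$.

Restriction to the special fiber and expansion along $\gamma$ send $f\in C_j$ to a series
$$f(\mu)\in\mu^{jd}B[[\mu^{-1}]], \tag{3}$$
and $\sigma(\mu)$ is $\mu^d$ times a unit. Moreover
$$(D_if)(\mu)=\partial_\mu^{(i)}\big(f(\mu)\big). \tag{4}$$
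Indeed (4) holds on $\kappa$, and therefore on $C$ by uniqueness of lifting along étale maps.

We claim that $d=1$. Every element of $F$ of value zero is a quotient of two elements of $S$ of value zero. These are regular on $\hat{\mathcal Y}$, and so are their homogeneous components. Since $\kappa\not\subset\kappa'$, some homogeneous $g\in S$, regular on $\hat{\mathcal Y}$ and necessarily of positive degree, has nonconstant $g(\mu)$. But $g\in F'[\lambda]$, so $g(\mu)$ is a polynomial and has a pole at infinity. By (3), $d\ge1$.

Now $D_d\sigma\in C_{1-d}$. By (4), its expansion is a unit of $B[[\mu^{-1}]]$. By (3), this expansion lies in $\mu^{(1-d)d}B[[\mu^{-1}]]$. Hence $d=1$.

Since $m>0$, we have $D_iu\equiv0\pmod t$ for all $u\in U$ and $i\ge1$. Thus $u(\mu)$ is independent of $\mu$, and $(u/\sigma)(\mu)$ vanishes at infinity. So $z$ is a base point of $U$. The function $s(\mu)\in k(W)$ is nonzero, hence is a unit at the general point $w$. Therefore $s/\sigma$ vanishes to order exactly one at $z$. By (c),
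$$Y_0\text{ is unibranch at }z. \tag{5}$$

*Step 3: a fixed point without negative weight.* Consider the dominant rational map
$$\Gamma:W\times\mathbb A^2\dashrightarrow\hat Y_0,\qquad (w',a,b)\mapsto a\cdot\gamma(w',b/a).$$
Because $d=1$, pullback by $\Gamma$ defines a ring homomorphism
$$\theta:C\to B[[a,b-1]],\qquad \theta f=a^jf(b/a)\quad(f\in C_j).$$
By (4), $\theta D_i=\partial_b^{(i)}\theta$. By (1), $\theta$ therefore intertwines $h$ with the $B$-linear substitution
$$(a,\,b-1)\mapsto\big((1+\varepsilon)a,\ (1+\varepsilon)(b-1)\big). \tag{6}$$

Let $\hat z$ be the closed point of $\operatorname{Spec}C$ defined by the preimage of the maximal ideal. It lies over $z$, and its ideal is $h$-stable by (6). Let $A$ be the complete local ring at $\hat z$. Then Lemma 7 applies to $A$, and $\theta$ extends to an equivariant local homomorphism $A\to B[[a,b-1]]$.

We claim that its kernel $\mathfrak p$ is $tA$. This is a case of Zariski's subspace theorem, and we include the short argument. Let $\nu$ be the order of vanishing at the closed point of the regular ring $B[[a,b-1]]$. On $k(W)(a,b)$ it is a divisorial valuation. Hence its restriction to the subfield $\Gamma^*\kappa$ has residual transcendence degree at least $\dim\hat Y_0-1$ over $k$. The fraction field of $A/\mathfrak p$ contains $\Gamma^*\kappa$, and $\nu$ is centered at the maximal ideal of $A/\mathfrak p$. Abhyankar's inequality gives
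$$\dim A/\mathfrak p\ge\dim\hat Y_0=\dim A/tA .$$
By (5), $A/tA$ is a domain. Since $t\in\mathfrak p$, the claim follows.

By (6), only the series $(1+\varepsilon)^j$ with $j\ge0$ occur on $B[[a,b-1]]$, so $\pi_{-1}$ vanishes there. Hence $\pi_{-1}A\subset tA$. As $\pi_{-1}$ is an $R$-linear projector, $\pi_{-1}A=t\,\pi_{-1}A$. Krull's intersection theorem gives
$$\pi_{-1}A=0. \tag{7}$$

*Step 4: the contradiction.* The only common zero of the functions $\psi_u$ on $\hat Y_K$ is $c=t^me$. This point lies on the closed subspace $\mathbb G_{m,R}\cdot e$ of $\hat{\mathcal Y}$, where it has coordinate $t^m$. Since $m>0$, its closure does not meet the special fiber. Therefore $t$ is nilpotent modulo the $\psi_u$ in $A$, say
$$t^N=\sum_l f_l\,\psi_{u_l},\qquad f_l\in A .$$
Apply $\pi_0$. By (2), Lemma 7 and (7),
$$t^N=\sum_l(\pi_{-1}f_l)\,\psi_{u_l}=0 .$$
This contradicts flatness. Hence $m=0$. ∎

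We now prepare the two applications. Let $\mathcal X$ be as in Theorem 1 or Theorem 2. After extending $R$, its generic fiber is $\mathbb P^n_K$ or a quadric in $\mathbb P^{n+1}_K$. In the second case $\mathcal X$ is regular, so $\mathcal O(1)$ extends to a line bundle $L$.

Put $V=H^0(\mathcal X,L)$. This is a free $R$-module, and $V/tV$ injects into $H^0(X_0,L)$. Let
$$\Phi:\hat{\mathcal X}\to\operatorname{Spec}\operatorname{Sym}V,\qquad \varphi:\mathcal X\dashrightarrow\operatorname{Proj}\operatorname{Sym}V$$
be the natural maps, and let $\mathcal Q$ be the closure of $\varphi(X_K)$.

In the case of Theorem 1, $\mathcal Q=\mathbb P^n_R$. In the case of Theorem 2, $\mathcal Q$ is defined by a quadratic form $q$ with nonzero reduction $q_0$. The form $q_0$ is irreducible, since a product of two nonzero sections cannot vanish on the integral space $X_0$. In both cases $\mathcal Q$ has normal generic fiber and reduced special fiber, so it is normal.

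The next two lemmas concern the quadric case.

**Lemma 8.** *Every member of $|L|$ on $X_0$ is a prime divisor.*

*Proof.* By smooth and proper base change, $H^2(X_0,\mathbb Q_\ell)$ is one-dimensional, where $\ell$ is invertible in $k$. Also $L^n=2$. Let $D$ be a nonzero effective divisor, and write $c_1(D)=r\,c_1(L)$. Both $D\cdot L^{n-1}=2r$ and $D^n=2r^n$ are integers, so $r\in\mathbb Z$.

Choose a birational morphism $p:X'\to X_0$ from a projective variety, and an ample divisor $H$ on $X'$. Then
$$0<p^*D\cdot H^{n-1}=r\;p^*L\cdot H^{n-1}.$$
Since $L$ is effective, $r\ge1$. A member of $|L|$ has $r=1$, so it is not a sum of two nonzero effective divisors. ∎

Let $\beta\in V\otimes V$ be the polar form of $q$. Since $q_0$ is irreducible over the algebraically closed field $k$, the reduction of $\beta$ has rank $\rho\ge2$, also in characteristic two. Write it as
$$\beta_0=\sum_{i=1}^\rho s_i\otimes s_i',$$
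with the $s_i$ linearly independent and the $s_i'$ linearly independent. Let $Z\subset X_0\times X_0$ be the divisor $\beta_0=0$.

**Lemma 9.** *Let $z\in X_0(k)$ be a common zero of the $s_i$ at which some $s_i$ vanishes to order exactly one. Then for every $y\in X_0(k)$, the complete local ring of $Z$ at $(z,y)$ is a domain.*

*Proof.* In formal coordinates $\xi$ at $z$ and $\eta$ at $y$, the equation of $Z$ is
$$g=\sum_i s_i(\xi)s_i'(\eta).$$
Since the $s_i'$ are linearly independent, $g\in(\xi)\setminus(\xi)^2$. Suppose that $g=g_1g_2$ with both factors nonunits. One factor, say $g_1$, does not lie in $(\xi)$. Then $g_1(0,\eta)$ is a nonzero nonunit of $k[[\eta]]$.

Let $\xi(\tau)$ be a formal arc centered at $z$ on which the $s_i$ do not all vanish. Let $l$ be the least order of the series $s_i(\xi(\tau))$, and let $c_i$ be their coefficients of $\tau^l$. Since $\tau$ does not divide $g_1(\xi(\tau),\eta)$, the series $g_2(\xi(\tau),\eta)$ is divisible by $\tau^l$. Divide by $\tau^l$ and set $\tau=0$. We find that $g_1(0,\eta)$ divides $\sum c_is_i'(\eta)$.

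By Lemma 8, distinct members of $|L|$ meet in codimension two, so their equations have no common factor in $k[[\eta]]$. Hence the point $[c_1:\dots:c_\rho]$ is independent of the arc. Choose $i$ with $c_i\ne0$, and choose $j\ne i$. The divisors of $s_i$ and $s_j$ are distinct prime divisors through $z$. So there is an arc centered at $z$ that lies in the first and not in the second. For this arc $c_i=0$, a contradiction.

Thus $g$ is irreducible in the factorial ring $k[[\xi,\eta]]$. ∎

*Proof of Theorems 1 and 2.* We choose a cone $\mathcal Y\subset\mathcal X$ satisfying the hypotheses of Proposition 4. We then show that $\varphi$ is an immersion at the vertex and propagate this along the translation.

*Step 1: the cone.* For Theorem 1, let $\mathcal Y=\mathcal X$. By Hensel's lemma there is a section $x$ whose reduction $\bar x$ is a smooth point of $X_0$ and is not a base point of $V$. Lift $x$ to $e\in\hat{\mathcal X}(R)$. Then (a) and (b) hold, and (c) holds with $s=\lambda$.

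For Theorem 2, we make the vertex generic by one more base change. Rename the present residue field $k_0$. Embed the local ring of $\mathcal X$ at the generic point of $X_0$ in a complete discrete valuation ring with algebraically closed residue field. Call these $R$ and $k$, and pull everything back. Lemmas 8 and 9 apply to the new family. The pair $Z\subset X_0\times X_0$ is defined over $k_0$, and $\mathcal X$ now has a section $x$ whose reduction $\bar x$ is generic over $k_0$.

Lift $x$ to $e\in\hat{\mathcal X}(R)$ and put $s_x=\beta(\,\cdot\,,e)\in V$. By genericity, $\bar x$ is not a base point of $V$ and $s_x$ is nonzero on $X_0$. Let $\mathcal Y$ be the divisor of $s_x$. It is flat over $R$, and $Y_0$ is integral by Lemma 8. The generic fiber $Y_K$ is the tangent hyperplane section at $x$. It is a cone with vertex $x$ over a smooth quadric of dimension $n-2\ge1$, so it is geometrically normal. Thus (a) and (b) hold.

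For (c), take for $s$ a lift of one of the $s_i$ that is not proportional to $s_x$ modulo $t$. Let $z$ be a base point as in (c). Then Lemma 9 shows that $Z$ is geometrically unibranch at $(z,\bar x)$. Hence the model of $Z$ over $k_0$ is geometrically unibranch at the image of that point. The image lies on the generic fiber of the second projection, and $Y_0$ is obtained from that generic fiber by a field extension. So $Y_0$ is unibranch at $z$.

In both cases, restriction $V\to U=H^0(\mathcal Y,L)$ is surjective and $U$ has rank $n+1$. For the quadric, the map $V/Rs_x\to U$ is an isomorphism over $K$. It is injective modulo $t$, because a section of $L$ on $X_0$ that vanishes on $Y_0$ is a multiple of $s_x$.

By Proposition 4 the operators $\partial^{(i)}$ are regular on $\hat{\mathcal Y}$. Define $h$ and $\psi_u$ as in (1) and (2), now with $c=e$.

*Step 2: $\varphi$ is an immersion at the vertex.* Let $A$ be the complete local ring of $\hat{\mathcal Y}$ at the reduction $\bar e$ of $e$. It is a domain, because $\hat{\mathcal Y}$ is normal and excellent. Let $I\subset A$ be the ideal of the section $e$. This ideal is $h$-stable, since the homotheties fix $e$, so Lemma 7 applies to $A$.

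Give the coordinate ring $S$ of the affine cone over $Y_K$ the grading in which the $\psi_u$ have degree one. Then
$$(A/I^j)\otimes_RK=S/S_{\ge j},$$
and $h$ acts on $S_l$ by $(1+\varepsilon)^l$.

The $R$-module $I/I^2$ has rank $n+1$. It is a quotient of the conormal module of $e$ in $\hat{\mathcal X}$, which is free of rank $n+1$. So the two modules coincide. In particular $I/I^2$ is free and $h$ acts on it by $1+\varepsilon$. Hence $\pi_1I$ surjects onto $I/I^2$.

Let $f\in\pi_1I$. By Lemma 7(i), its image in each $S/S_{\ge j}$ is homogeneous of degree one. So there is $u\in U\otimes K$ with $f-\psi_u\in I^jA[1/t]$ for all $j$. By Krull's theorem, $f=\psi_u$.

In fact $u\in U$. Otherwise $u'=t^Nu\in U\setminus tU$ for some $N>0$, and $u'-u'(e)\in tA$. Then $u'$ is constant on $\hat Y_0$. Being homogeneous of degree one, it vanishes there, which contradicts $u'\notin tU$.

Thus the $\psi_u$ with $u\in U$ generate the conormal module of $e$. Since $V\to U$ is surjective, $\Phi$ is unramified at $\bar e$, and $\varphi$ is unramified at $\bar x$.

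Let $\mathcal X^\circ$ be the complement of the base locus of $V$, and let $O\subset\mathcal X^\circ$ be the open set on which $\varphi$ is quasi-finite. The morphism $\varphi:\mathcal X^\circ\to\mathcal Q$ is separated and birational, and $\mathcal Q$ is normal. By Zariski's main theorem, $\varphi|_O$ is an open immersion. Its inverse is a section of a separated morphism, so $O$ is open and closed in the irreducible space $\varphi^{-1}(\varphi(O))$. Hence
$$\varphi^{-1}(\varphi(O))=O,\qquad\text{and in particular}\qquad \varphi^{-1}(\varphi(\bar x))=\{\bar x\}. \tag{8}$$

*Step 3: propagation.* For a closed point $\hat z\in\hat Y_0$, the formula
$$f\mapsto\sum_i(\partial^{(i)}f)(\hat z)\,\tau^i$$
defines an arc $\alpha:\operatorname{Spec}k[[\tau]]\to\hat Y_0$ centered at $\hat z$. It satisfies
$$\Phi(\alpha(\tau))=\Phi(\hat z)+\tau\,\Phi(\bar e). \tag{9}$$

Suppose that $V$ has a closed base point $z$. Then $z\in Y_0$, and $\Phi(\hat z)=0$ for $\hat z$ over $z$. By (9), the generic point of $\alpha$ lies over a point of $\mathcal X^\circ$ that maps to $\varphi(\bar x)$. By (8), it lies over $\bar x$. Specializing gives $z=\bar x$, which is not a base point. So $\varphi:\mathcal X\to\mathcal Q$ is a morphism. It is proper and surjective.

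Let $\Sigma\subset\hat Y_0$ be the ramification locus of $\Phi|_{\hat Y_0}$. It is defined by the zeroth Fitting ideal of the sheaf of relative differentials. For each $N$, the $\partial^{(i)}$ define an automorphism of $\hat Y_0\times\operatorname{Spec}k[\tau]/(\tau^N)$ covering translation by $\tau\Phi(\bar e)$. So they preserve this Fitting ideal. Consequently, if $\hat z\in\Sigma$, the arc $\alpha$ lies in $\Sigma$.

Since $\varphi$ is proper, $\Phi(\Sigma)\cup\{0\}$ is a closed cone. If $\Sigma$ were nonempty, then by (9) this cone would contain an affine line with direction $\Phi(\bar e)$, and hence would contain $\Phi(\bar e)$. This contradicts (8) and Step 2. So $\varphi|_{Y_0}$ is unramified.

*Step 4: conclusion.* For Theorem 1 we have $Y_0=X_0$. So $O=\mathcal X$, and $\varphi$ is an isomorphism onto $\mathbb P^n_R$.

For Theorem 2, $Y_0$ is the full preimage of the hyperplane section $Q_0\cap\{s_x=0\}$. Hence $Y_0\subset O$, and $\varphi$ is an isomorphism over a neighborhood of this hyperplane section. In particular $Q_0$ is smooth along it. But every singular point of $Q_0$ lies in the kernel of $\beta_0$, and therefore on $s_x=0$. So $Q_0$ is smooth.

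Now $\varphi$ is a morphism of smooth $R$-spaces. Its Jacobian determinant has no zero on $X_K$ and does not vanish at $\bar x$. Since $X_0$ is irreducible, it vanishes nowhere. Thus $O=\mathcal X$, and $\varphi$ is an isomorphism onto the smooth quadric $\mathcal Q$. ∎

**Remark.** In Proposition 4, the hypothesis that $L$ is a line bundle is what provides the local generator $\sigma$ at the end point $z$ of a general orbit, and this yields $d=1$. In the example following Theorem 3, that end point is the vertex of the singular cone, the one point at which the extension of $\mathcal O(1)$ is not locally free.

*Proof of Theorem 3.* It suffices to show that the set of points of $T$ with geometric fiber of the given type is open and closed. This is étale local on $T$, so by Noetherian approximation we may assume that $T$ is a Noetherian scheme. It is then enough to show that the set is stable under specialization and generization. Thus we may take $T=\operatorname{Spec}R$, with $R$ a complete discrete valuation ring with algebraically closed residue field.

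Suppose that the geometric generic fiber is of the given type. After a finite extension of $R$, the bundle $\mathcal O(1)$ is defined on the generic fiber, and it extends to the regular space $X$. Theorem 1 or Theorem 2 then applies.

Conversely, suppose that the special fiber is $\mathbb P^n$ or a smooth quadric. Since $H^2(\mathcal O)=0$ on it, $\mathcal O(1)$ lifts to every infinitesimal neighborhood, and then to $X$ by the existence theorem. Since $H^1(\mathcal O(1))=0$, its sections lift as well. They define a morphism to a projective space over $R$ which is a closed immersion on the special fiber, and hence is a closed immersion. By flatness, the generic fiber is $\mathbb P^n$ or a smooth hypersurface of degree two, respectively. ∎
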